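\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\bc}{\mathbf c}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title[Non-convergence of the weighted inertia-energy approach]{Non-convergence of the weighted inertia-energy approach for smooth initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that minimizers of weighted inertia-energy functionals need not converge as the regularization parameter vanishes, even if there is no forcing term and the initial data are smooth, compactly supported and arbitrarily small. The result holds for the defocusing wave equation with potential $|w|^r/r$, for every odd integer $r\ge3$ and in all sufficiently large dimensions.
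\end{abstract}

\maketitle

\begin{flushleft}
{\bf AMS Classification Numbers (2020):} 35L71, 49J45, 35A02
\end{flushleft}

\section{Introduction}

De Giorgi proposed to solve the Cauchy problem
\begin{equation}\label{wave}
w''-\Delta w=-|w|^{r-2}w\quad\mbox{in }(0,+\infty)\times\R^N,\qquad w(0,\cdot)=w_0,\quad w'(0,\cdot)=w_1,
\end{equation}
by minimizing, under the same initial conditions, the convex \emph{weighted inertia-energy} functional
\begin{equation}\label{WIE}
\mathcal I_\eps(w):=\int_0^{+\infty}\!\!\int_{\R^N}e^{-t/\eps}\Big\{\frac{\eps^2}2|w''|^2+\frac12|\nabla w|^2+\frac1r|w|^r\Big\}\,dx\,dt.
\end{equation}
He conjectured in \cite{DG}, for $w_0,w_1\in C_c^\infty(\R^N)$ and $r=2k$, that the minimizers $w_\eps$ have a limit as $\eps\to0$ and that this limit solves \eqref{wave}. Serra and Tilli \cite{ST} proved convergence \emph{along subsequences}, without restricting $r$ to even integers. Their theorem was extended to other hyperbolic equations in \cite{ST2}, and to forced equations by Tentarelli and Tilli \cite{TT} and by Mainini and Percivale \cite{MP}.

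Whether the whole family converges in the supercritical range is recorded as an open problem in \cite{MP}, even for smooth compactly supported data. Since $w_\eps$ is unique, a positive answer would select a canonical weak solution; see \cite[Section 1.1.4]{S}.

\medskip

We answer this question in the negative. For every odd integer $r\ge3$ and every large $N$, Theorem \ref{main} provides arbitrarily small data in $C_c^\infty(\R^N)$ for which two subsequences of $(w_\eps)$ converge to different solutions. The simplest case is the equation $w''-\Delta w=-|w|w$. The proof uses that $|w|^{r-2}w$ has only finitely many derivatives at $w=0$. \emph{It does not cover the even exponents of De Giorgi's original formulation}; see Remark \ref{even}.

\medskip

As long as a smooth solution exists, all weak solutions obeying the energy inequality coincide with it \cite{Str}, so a counterexample has to pass through a singularity. Instabilities of supercritical defocusing waves were found in \cite{L,IMM}. Blow-up was proved by Tao \cite{T} for systems, and recently by Cadiot, Ionescu and Palasek \cite{CIP} and by Shao, Wei and Zhang \cite{SWZ} for real scalar equations with even $r$. These results do not describe what happens after the singularity. Non-uniqueness in a wider class of singular weak solutions is obtained in \cite{QZ}. Lack of selection by vanishing diffusion is known for passive scalars with rough velocity fields \cite{CCS}.

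\medskip

The proof has three parts. First, we let a small smooth solution graze the value zero infinitely often, just outside a backward light cone. This produces an incoming spherical wave with a prescribed profile, which focuses at the vertex. That a non-smooth power destroys the regularity of smooth data is known for heat and Schr\"odinger equations \cite{CDW}; here the singular part has to be prescribed.

Second, we choose the profile so that, at each of infinitely many scales, it reads a number carried by the outgoing wave, applies an oscillating function to it, and passes the result to the next larger scale. This works for every radial finite energy continuation obeying the energy inequality. The profile is assembled from large controls acting for short times, in the spirit of the saturation method of Agrachev and Sarychev \cite{AS}.

Third, $w_\eps$ depends continuously on the data, and the intermediate value theorem and Baire's theorem exclude convergence. No description of the minimizers near the singularity is needed.

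\subsection*{Plan of the paper}
Section \ref{s2} fixes the notation and states the theorem. Section \ref{s3} collects facts about minimizers and the estimates for controls. The incoming profiles are built in Section \ref{s4}, and the initial data generating them in Section \ref{s5}. The theorem is proved in Section \ref{s6}. The appendix contains the construction of an auxiliary linear wave.

\section{Main result}\label{s2}

\subsection{Assumptions}
Throughout, $r\ge3$ is an odd integer, $N$ is large in terms of $r$, and
\[
p:=r-1,\qquad g(s):=|s|^{p-1}s,\qquad \nu:=\frac{N-1}2,\qquad \gamma:=\nu-\frac2{p-1}.
\]
Since $p$ is even, $g(s)=\pm s^p$ for $\pm s\ge0$. Let $H:=H^1(\R^N)\cap L^r(\R^N)$. For $w_0,w_1\in H$, we denote by $w_\eps$ the minimizer of \eqref{WIE} among the functions in $H^2_{loc}([0,+\infty);L^2(\R^N))$ with these initial data. An \emph{energy solution} is a distributional solution of \eqref{wave} with $(w,w')\in L^\infty_{loc}([0,+\infty);H\times L^2)$ such that
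\[
\mathcal E(t):=\int_{\R^N}\Big(\frac12|w'|^2+\frac12|\nabla w|^2+\frac1r|w|^r\Big)dx\le\mathcal E(0)\qquad\mbox{for a.e. }t>0.
\]

\subsection{Radial solutions}
For radial $w$ we set
\[
u:=t-1-|x|,\qquad v:=t-1+|x|,\qquad \psi:=|x|^\nu w.
\]
The backward light cone with vertex $(t,x)=(1,0)$ is $\{v\le0\}$. Away from the axis $\{u=v\}$, equation \eqref{wave} reads
\begin{equation}\label{null}
\psi_{uv}+q\psi+\kappa g(\psi)=0,\qquad q:=\frac{\nu(\nu-1)}{(v-u)^2},\qquad \kappa:=\frac14\Big(\frac{v-u}2\Big)^{-\nu(p-1)}.
\end{equation}
It is invariant under the scaling $\psi\mapsto\lambda^{-\gamma}\psi(\lambda u,\lambda v)$.

If $w$ is a radial energy solution, then $\psi$ is continuous off the axis, and hence so is $\psi_{uv}$. Locally, $\psi$ is thus the sum of an $H^1$ function of $u$, an $H^1$ function of $v$ and a $C^1$ function. Therefore d'Alembert's formula, uniqueness for the Cauchy and Goursat problems, and the energy identity hold away from the axis.

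\subsection{Main result}

\begin{theorem}\label{main}
Let $r\ge3$ be an odd integer. There exists $N_0=N_0(r)$ such that, for every $N\ge N_0$, $m\in\mathbb N$ and $\delta_0>0$, there are radial functions $w_0,w_1\in C_c^\infty(\R^N)$, supported in $\{|x|\le2\}$, with
\[
\|w_0\|_{C^m}+\|w_1\|_{C^m}\le\delta_0
\]
and with the following property. There are two vanishing sequences $(\eps_n)$, $(\eps_n')$ such that $w_{\eps_n}$ and $w_{\eps_n'}$ converge, a.e. and in $L^2_{loc}$, to two different energy solutions of \eqref{wave}.

In particular, the family $(w_\eps)$ has no limit as $\eps\to0$, either almost everywhere or in the sense of distributions.
\end{theorem}

\begin{remark}\rm
The functional \eqref{WIE} enters the proof only through Lemma \ref{minimizers}. Therefore every approximation scheme with the two properties listed there fails to converge for some data as in the theorem.
\end{remark}

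\begin{remark}\label{even}\rm
If $r\ge4$ is even, small data in $C_c^\infty$ give global smooth solutions \cite{So}, and the whole family converges by \cite{ST,Str}. So the parity assumption cannot be dropped from Theorem \ref{main}. For even $r$ and large smooth data we do not decide the question.
\end{remark}

\section{Some preliminary estimates}\label{s3}

\begin{lemma}\label{minimizers}
{\rm(a)} For $\eps\in(0,1/2)$ the minimizer $w_\eps$ exists and is unique. It is radial if the data are radial. It depends continuously on $(w_0,w_1)\in H\times H$, in the weak topology of $L^2((0,T)\times\R^N)$ for every $T$.

{\rm(b)} If $\eps_n\to0$ and $(w_0^n,w_1^n)\to(w_0,w_1)$ in $H\times H$, then a subsequence of the corresponding minimizers converges, a.e. and in $L^2_{loc}$, to an energy solution with data $(w_0,w_1)$.
\end{lemma}

\begin{proof}
Existence is \cite[Lemma 4.1]{MP}. Strict convexity gives uniqueness, and hence radial symmetry. If the data converge, adding $(w_0^n-w_0)+t(w_1^n-w_1)$ to $w_\eps$ shows that the upper limit of the minimum values is at most $\mathcal I_\eps(w_\eps)$. By lower semicontinuity, every weak limit point of the minimizers is $w_\eps$.

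For fixed data, (b) is \cite[Theorem 1.1]{ST}, or \cite[Theorem 2.1]{MP} with zero forcing. The proof in \cite[Section 5]{MP} rests on the a priori bounds of its Steps 1 and 2, and on the bound $\mathcal E(0)+o(1)$ for the approximate energy. The constants and the term $o(1)$ depend on the data only through their norms in $H$, so the same proof applies to convergent data.
\end{proof}

The next lemma is the weak-strong uniqueness principle of \cite{Str}.

\begin{lemma}\label{weakstrong}
If $\tilde w$ is a compactly supported $C^2$ solution of \eqref{wave} on $[0,T]\times\R^N$, then every energy solution $w$ with the same data equals $\tilde w$ for $t\le T$.
\end{lemma}

\begin{proof}
Let $z=w-\tilde w$ and $D(t)=\int\frac12|\nabla_{t,x}z|^2+\frac1r(|w|^r-|\tilde w|^r)-g(\tilde w)z\,dx$. The energy inequality and the two equations give
\[
D(t)\le\int_0^t\!\!\int|\tilde w'|\,|g(w)-g(\tilde w)-g'(\tilde w)z|\le C\int_0^t\!\!\int(z^2+|z|^r)\le C\int_0^t(D+\|z\|_{L^2}^2).
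\]
Since $\|z(t)\|^2_{L^2}\le C\int_0^tD$, Gronwall's lemma applies.
\end{proof}

We now regard \eqref{null} as a control system. The variable $v$ plays the role of time, and the control is the incoming profile $G$ at $u=-\infty$:
\begin{equation}\label{control}
\psi(u,v)=\psi(u,v_0)+G(v)-G(v_0)-\int_{v_0}^v\!\int_{-\infty}^u\big(q\psi+\kappa g(\psi)\big).
\end{equation}
In the rest of this section $v$ stays in a bounded subset of $[1,+\infty)$, and $u\le a$ for some $a\in[0,1/2]$. The solution on such a half-line does not depend on larger values of $u$, and our controls will not depend on $a$. For functions $\chi,e$ of $u$, with $e(-\infty)=0$, let
\[
|\chi|_*:=\sup\,(1-u)^{-1/2}|\chi(u)|,\qquad \|e\|:=\sup\,(1-u)^{3/2}|e'(u)|.
\]
Then $\sup|e|\le3\|e\|$ and
\begin{equation}\label{basic}
\Big\|\int_{-\infty}^u(q\chi+\kappa g(\chi))\Big\|\le C\big(|\chi|_*+|\chi|_*^p\big).
\end{equation}
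By contraction, \eqref{control} has a unique solution as long as $|\psi|_*$ stays bounded, and this solution depends continuously on $G$ in the uniform norm.

An \emph{operation} is a smooth control $G$ with compact support in an interval $(v_0,v_0+\tau)$. Its \emph{duration} is $\tau$ and its \emph{cost} is $\int|G'|^2$. It transforms the \emph{state} $\psi(\cdot,v_0)$ into $\psi(\cdot,v_0+\tau)$. To \emph{wait} is to use $G=0$.

In Sections \ref{s3} and \ref{s4}, constants $C$ depend on $N$ and $p$, while exponents $b$ \emph{depend only on $p$}. Both may change from line to line.

\begin{lemma}\label{operations}
Let $X\ge2$. For each of the following maps there is an operation, starting at any given $v_0$, with duration at most $1/X$ and cost at most $CX^b$, which realizes the map on all states $|\chi|_*\le X$ up to an error $\|e\|\le1/X$. During the operation, $|\psi|_*\le CX^b$.
\begin{itemize}
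\item[(T)] The \emph{translation} $\chi\mapsto\chi+h$, where $h$ is smooth, $h=0$ for $u\le0$, and $\|h\|_{C^{p+2}}\le X$. For the family $ch$, $|c|\le2$, the control can be taken continuous in $c$, in every $C^k$ norm, with fixed duration.
\item[(K)] The \emph{kick} $\chi\mapsto\chi-\int_{-\infty}^uV\chi$ with given gain $\Lambda\in(0,X]$ on a given interval $I\subset[0,1/2]$, $|I|\ge1/X$. Here $V$ is some function, independent of $\chi$ and supported in $I$, with $0\le V\le CX^2$ and $\int V=\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
It suffices to find Lipschitz controls vanishing at the endpoints, since these can be slightly delayed and mollified. Fix $0\le\zeta\in C_c^\infty(0,1)$ with $\int\zeta^p=1$, and let $U(u):=\int_{-\infty}^u\kappa(s,v_0)\,ds$.

\step{Step 1. Pulses.} Let $|\chi|_*\le Y$, $1\le|\beta|\le Y$ and $A\ge CY^b$. Take
\[
G=-\operatorname{sign}(\beta)\,A\,\zeta\big((v-v_0)/\tau\big),\qquad \tau=|\beta|A^{-p}.
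\]
As long as $|\psi|_*\le CA$, \eqref{basic} gives $|\psi-G-\chi|_*\le C\tau A^p\le CY$, so this bound persists. Now $\int g(G)\,dv=-\beta$ and $|g(\psi)-g(G)|\le C(A^{p-1}|\psi-G|+|\psi-G|^p)$. The term $q\psi$ contributes $O(\tau A)$, and $\kappa$ varies by a relative amount $O(\tau)$. Hence the final state is $\chi+\beta U+e$ with $\|e\|\le CY^b/A$. The cost is at most $CA^{p+2}$.

\step{Step 2. Translations.} We have $g^{(p+1)}=2\,p!\,\delta$, where $\delta$ is the Dirac mass. Therefore every smooth $Z$ supported in the interior of a compact interval $L$ can be written as
\begin{equation}\label{repr}
Z(y)=\int_Lg(y-s)\big(m_+(s)-m_-(s)\big)ds,\qquad y\in\R,
\end{equation}
with $m_-:=1+\max|Z^{(p+1)}|$ and $m_+:=m_-+Z^{(p+1)}/(2\,p!)$. These functions are at least $1$ and have the same integral $T$ over $L$.

Extend $h$ so that $h'$ is supported in $[0,3/4]$. Define $Z$ by $h'=\kappa(\cdot,v_0)Z(U)$, and let $L=[0,U(7/8)]$. Let $\sigma_\pm:[0,T]\to L$ run through $L$ from $0$ and back, with speed $2/m_\pm(\sigma_\pm)$. Then
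\[
\int_0^Tg(y-\sigma_\pm(s))\,ds=\int_Lg(y-s)m_\pm(s)\,ds.
\]
For each of the two signs, perform the following three moves:
\begin{enumerate}
\item add $\mp AU$ by Step 1;
\item starting at the current time $v_1$, apply $G=\pm A\sigma_\pm(A^p(v-v_1))$ for a time $TA^{-p}$;
\item add $\pm AU$ by Step 1.
\end{enumerate}
The pulses are chosen with error and duration at most $A^{-2}$. During the second move, \eqref{basic} shows as before that $|\psi\pm A(U-\sigma_\pm)|_*\le CX^b$. Thus the three moves add $\pm\kappa\int_0^Tg(U-\sigma_\pm)\,ds$ to $\chi'$, with an error $\|e\|\le CX^b/A$. By \eqref{repr}, the two signs together add $h'$. Choosing $A=CX^b$ proves (T). For the family $ch$ we keep $m_-$ and replace $m_+$ by $m_-+cZ^{(p+1)}/(2\,p!)$.

\step{Step 3. Kicks.} Let $m$ be a large integer, $A=m^2$ and $\tau=m^{-3}A^{1-p}\le m^{-5}$. Divide $I$ into equal cells $I_1<\dots<I_m$. Let $h_i$ be the function $\theta\zeta$ rescaled to $I_i$, where $\theta>0$ is chosen so that $V:=\kappa(\cdot,v_0)\sum_ig'(h_i)$ has integral $\Lambda$.

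A \emph{cycle on $I_i$} consists in translating by $Ah_i$, waiting for a time $\tau$, and translating by
\[
-Ah_i+\tau\int_{-\infty}^u(Aqh_i+A^p\kappa h_i^p),
\]
with $q,\kappa$ evaluated when the wait begins. The translations are taken with error and duration at most $m^{-6}$. We perform $m^3$ cycles on $I_m$, then $m^3$ cycles on $I_{m-1}$, and so on \emph{from right to left}. The total duration is $O(1/m)$.

Suppose that a cycle starts from a state $\chi_0$ with $|\chi_0|_*\le CX^2$. Since $\tau A^p|I_i|\le m^{-2}$, during the wait we have $|\psi-Ah_i-\chi_0|_*\le CX^bm^{-2}$. Moreover
\[
g(Ah_i+z)=A^ph_i^p+A^{p-1}g'(h_i)z+O\big((Ah_i)^{p-2}z^2+|z|^p\big).
\]
Hence the cycle adds to $\chi_0'$ the term $-m^{-3}V\chi_0\mathbf 1_{I_i}$, an error supported in $I_i$ and bounded by $CX^bm^{-4}$, and the derivative of an error with $\|e\|\le CX^bm^{-5}$. After all $m^4$ cycles, these errors sum to $\|e\|\le CX^b/m$.

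Up to these errors, cycles on the cells to the right of $I_i$ do not affect $I_i$. The cycles on $I_i$ change the state there by at most $CX^b|I_i|$. So in every cycle on $I_i$ we have $\chi_0=\chi+O(X^b/m)$ on $I_i$. This propagates the bound $|\chi_0|_*\le CX^2$ and shows that the final state is $\chi-\int_{-\infty}^uV\chi+e$, with $\|e\|\le CX^b/m$. It remains to take $m$ of order $CX^b$.
\end{proof}

\begin{lemma}\label{erase}
Let $X\ge2$, and let $[a_1,a_2]\subset[0,a]$ have length at least $1/X$. There is an operation, which we call \emph{erasing $[a_1,a_2]$}, that obeys the bounds on duration, cost and $|\psi|_*$ of Lemma \ref{operations} and has the following property. If $|\chi|_*\le X$ and $\int_{a_1}^{a_2}|\chi'|^2\le X^2$, then the new state is $\tilde\chi=\chi+z+e$, where $\|e\|\le1/X$, $z=0$ for $u\le a_1$, $z$ is constant for $u\ge a_2$, and $|z'|\le CX^b$. Moreover
\[
|\tilde\chi|\le2|\chi(a_1)|+1\ \mbox{ on }[a_1,a_2],\qquad |\tilde\chi|\le1/X\ \mbox{ on }[a_1+1/X,a_2].
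\]
\end{lemma}

\begin{proof}
Divide the interval into $m=\lceil100X^4\rceil$ equal cells. Apply kicks of gain $1$ to them \emph{from left to right}, each with error and duration at most $m^{-2}$. Up to errors, the previous kicks add a constant on the current cell. So the state oscillates there by at most $X/\sqrt m+O(1/m)$. The kick subtracts a weighted mean, and leaves at the right endpoint a value not exceeding this oscillation, up to its error. On the next cell the state is then at most twice as large before the kick, and at most four times as large after it. On the first cell the supremum is at most doubled, up to errors.
\end{proof}

\section{Incoming profiles and sensitive dependence}\label{s4}

Fix $\Psi\in C_c^\infty(\R)$ with $|\Psi|\le1$ and $\Psi(y)=\sin2\pi y$ on $[-4,4]$. Let $R=2^n$, with $n$ even and large, and let $\ell:=1/R$. We define a \emph{block} of operations for $v\in[1,R]$. Only its effect on $\{u\le\ell\}$ will be used.

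For $i=1,\dots,n$, the \emph{amplifier} $\mathsf A_i$ starts at $v_i:=\frac34\,2^i$. It is a kick of gain $1+2^\gamma$ on the interval
\[
\Big[\ell\Big(\frac12+\frac{i-1}{4n}\Big),\ \ell\Big(\frac12+\frac i{4n}\Big)\Big],
\]
obtained from Lemma \ref{operations} with $X=R^3$ after rescaling $v_i$ to $1$. In the rescaled variables its cost is at most $CR^{b_1}$, for some $b_1=b_1(p)\ge1$. Set $K:=R^{b_1}$. The block begins with the following operation.

\begin{lemma}\label{fold}
For $c\in[-2,2]$ there is an operation $\mathsf S_c$, continuous in $c$, which starts at $v=1$, lasts at most $1/4$, and costs at most $CR^{b_2}$, with $b_2=b_2(p)$. It has the following properties.
\begin{itemize}
\item[(i)] On $\{u\le0\}$, it changes every state with $|\chi|_*\le1$ by an error $\|e\|\le R^{-3}$.
\item[(ii)] If in addition $\int_0^\ell|\chi'|^2\le K^2$, then the new state is bounded by $C$ on $[0,\ell]$ and equals $\Psi(y)+c+O(1/R)$ on $[\ell/2,\ell]$. Here $y$ is a weighted mean of $\chi$ over $[\frac34\ell^2,\ell^2]$.
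\end{itemize}
\end{lemma}

\begin{proof}
Let $\delta:=R^{-4}K^{-2p}$. We use Lemmas \ref{operations} and \ref{erase} with $X=R^b$, so large that they apply and that all their errors and durations are at most $\delta^2$. In case (ii) we have $|\chi|\le2K$ on $[0,\ell]$.

Write $\Psi$ in the form \eqref{repr}. Choose consecutive intervals $I_-,W_1,I_+,W_2$ in $[0,\ell/4]$, starting at $\ell^2+\delta$, such that $|W_1|=|W_2|=\delta$ and $\int_{I_\pm}\kappa(u,1)\,du=\sigma T$. Here $\sigma$ is a small constant multiple of $\ell$. Define increasing maps $s_\pm:I_\pm\to L$ by $\kappa(u,1)\,du=\sigma m_\pm(s)\,ds$.

Erase $[\ell^2,\ell]$, and apply a kick of gain $1/\delta$ on $[\ell^2-\delta,\ell^2]$. On $[\ell^2+\delta,\ell]$ the state is now $-y/\delta+O(\delta)$, with $y$ as in the statement. Apply kicks of gain $2$ on $W_1$ and of gain $1$ on $W_2$. The state becomes $\pm y/\delta+O(\delta)$ on $I_\pm$, and $O(\delta)$ to the right of $W_2$. Next translate by $\mp s_\pm/\delta$ on $I_\pm$, cut off within distance $\delta$ of the endpoints.

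At this point the state is $O(K/\delta)$ on $[0,\ell]$. Outside a set of length $O(\delta)$, it equals $\pm(y-s_\pm)/\delta+O(\delta)$ on $I_\pm$ and is $O(K)$ on the rest of $[0,\ell]$.

Now wait for a time $\tau=\delta^p$. By \eqref{basic} the state changes by $O(K^p)$. Replacing $\psi$ by its initial value in \eqref{control} therefore produces an error $O(\tau(K/\delta)^{p-1}K^p)=O(K^{2p}\delta)$. The exceptional set, the region outside $I_\pm$, the term $q\psi$ and the variation of $\kappa$ contribute no more than this. Since $g$ is odd and homogeneous, on $[\ell/4,\ell]$ the state becomes
\[
-\sigma\int_Lg(y-s)(m_+-m_-)(s)\,ds+O(K^{2p}\delta)=-\sigma\Psi(y)+O(R^{-4}).
\]

Apply a kick of gain $1/\sigma$ on $[\ell/4,\ell/2]$. The state is then bounded by $C$ on that interval, and equals $\Psi(y)+O(1/R)$ on $[\ell/2,\ell]$. Next erase $[0,\ell/4]$. This is allowed, because the derivative of the state has $L^2(0,\ell)$ norm at most $CR^b$. As the state is $O(1/R)$ at $\ell/4$, erasing changes it by $O(1/R)$ for $u\ge\ell/4$. Finally translate by $ch$, where $0\le h\le1$, $h=0$ for $u\le\ell/4$ and $h=1$ for $u\ge\ell/2$. This proves (ii).

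On $\{u\le0\}$ all the above translations, kicks and erasures act as the identity up to their errors, and the wait contributes $O(\delta^p)$. This proves (i).
\end{proof}

Since $b_2$ depends only on $p$, we may assume that $N$ is so large that
\begin{equation}\label{largeN}
2\gamma-1\ge b_2,\qquad \gamma\ge p+4.
\end{equation}
Let $G^c$ be the control on $[1,R]$ made of $\mathsf S_c,\mathsf A_1,\dots,\mathsf A_n$, with waits in between. Let $\mathcal C:=[-2,2]^{\{0,1,2,\dots\}}$, with the product topology. For $\bc=(c_j)\in\mathcal C$ define
\[
G_\bc(v):=R^{-(j+1)\gamma}G^{c_j}(R^{j+1}v),\qquad R^{-j-1}\le v\le R^{-j}.
\]
Rescaling an operation by a factor $\lambda$ multiplies its cost by $\lambda^{2\gamma-1}$. Hence, by \eqref{largeN},
\begin{equation}\label{cost}
\int_0^v|G_\bc'|^2\le C(R^{b_1}+R^{b_2+1-2\gamma})\,v^{2\gamma-1}\le CK\,v^{2\gamma-1}\qquad\mbox{for }v=R^{-j}.
\end{equation}
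Moreover $|G_\bc^{(i)}(v)|\le C_{R,i}\,v^{\gamma-i}$ for all $i$, uniformly in $\bc$. The output of the $j$-th block is measured by
\[
\xi_j(\psi):=\mbox{mean of }R^{j\gamma}\psi(R^{-j}u,R^{-j}v)\mbox{ over }(u,v)\in[\tfrac34\ell^2,\ell^2]\times[\tfrac78,1].
\]

\begin{proposition}\label{chain}
Let $C_0=C_0(N,p)$ be given, and let $R$ be large enough. Let $\psi$ be continuous on $\{0<v\le1,\ u<v\}$ and satisfy \eqref{control} with $G=G_\bc$ whenever $u<v_0\le v$. Assume that
\begin{equation}\label{flux}
\int_{-\infty}^v(\psi_u^2+q\psi^2)\,du\le C_0\int_0^v|G_\bc'|^2\qquad\mbox{for }0<v\le1.
\end{equation}
Then $|\xi_0(\psi)-\Psi(\xi_1(\psi))-c_0|\le1/20$.
\end{proposition}

No condition other than \eqref{flux} is imposed on the axis, so $\psi$ is not determined by $G_\bc$.

\begin{proof}
By \eqref{flux} and the one-dimensional Sobolev inequality,
\begin{equation}\label{growth}
|\psi|\le C_R\,v^{\gamma-1/2}(v-u)^{1/2}.
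\end{equation}

\step{Step 1. The region $u\le0$.} Let
\[
E(v):=\int_{-\infty}^0\Big(\psi_u^2+q\psi^2+\frac{2\kappa}{p+1}|\psi|^{p+1}\Big)du.
\]
We claim that, whenever $v$ is not inside an operation,
\begin{equation}\label{clean}
E(v)\le CR^{-6}v^{2\gamma-1}.
\end{equation}

Consider first the solution $\psi^J$ on $\{u\le0\}$ which vanishes for $v\le R^{-J}$ and is driven by $G^J:=G_\bc\mathbf 1_{\{v\ge R^{-J}\}}$. Since $q$ and $\kappa$ depend only on $v-u$, its energy $E$ does not increase during waits. Rescale the starting time of an operation to $1$. By Lemmas \ref{operations} and \ref{fold}(i), the operation turns a small energy $E$ into at most $2E+CR^{-6}$. Consecutive starting times have ratio at least $4/3$, and $(4/3)^{1-2\gamma}\le1/4$. By induction, $\psi^J$ exists and satisfies \eqref{clean} and \eqref{growth}, uniformly in $J$.

Letting $v_0\to0$ in \eqref{control} and using \eqref{growth}, we get $|\psi|+|\psi^J|\le C_Rv^\gamma$ on $\{u\le0\}$. The difference $D=\psi-\psi^J$ solves
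\[
D=G_\bc-G^J-\int_0^v\!\int_{-\infty}^uPD,\qquad 0\le P\le\frac{C_R}{(v-u)^2},
\]
and $|G_\bc-G^J|\le C_RR^{-J}v^{\gamma-1}$. For $u\le0$, the function $\omega:=v/(v-u)\le1$ is nondecreasing in $v$, whence
\[
\int_0^v\!\int_{-\infty}^u\frac{v^{\gamma-1}\omega^i}{(v-u)^2}\le\frac{v^{\gamma-1}\omega^{i+1}}{(i+1)(\gamma-1)},\qquad i\ge0.
\]
Iteration gives $|D|\le C_RR^{-J}v^{\gamma-1}$. So $\psi^J\to\psi$, and \eqref{clean} follows by lower semicontinuity.

\step{Step 2. The region $0\le u\le\ell$.} Rescale any block to $[1,R]$, and call its parameter $c$. By \eqref{cost}, \eqref{flux} and \eqref{clean}, the state at $v=1$ satisfies the assumptions of Lemma \ref{fold}(ii). Let $y$ be the mean appearing there, and let $\bar y:=\Psi(y)+c$.

During a wait starting at $v_0$ we have
\[
\psi(u,v)-\psi(u,v_0)=\psi(0,v)-\psi(0,v_0)-\int_{v_0}^v\!\int_0^u(q\psi+\kappa g(\psi)).
\]
By \eqref{clean}, $|\psi(0,v)|\le CR^{-3}v^\gamma$. Hence a state of size $O(v_0^\gamma)$ on $[0,\ell]$ changes there by $O(v_0^\gamma/R)$, as long as $v\le2v_0$.

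To the right of its interval, $\mathsf A_i$ subtracts $1+2^\gamma$ times a weighted mean of the state over that interval. After $\mathsf A_i$, or after $\mathsf S_c$ if $i=0$, let
\[
M_i:=2^{-i\gamma}\sup_{[0,\ell]}|\psi|,\qquad d_i:=\sup_{[\ell(\frac12+\frac i{4n}),\,\ell]}\big|(-2^\gamma)^{-i}\psi-\bar y\big|.
\]
Then $M_0\le C$ and $d_0\le C/R$, and inductively
\[
M_i\le2^{-\gamma}M_{i-1}+C,\qquad d_i\le(1+2^{1-\gamma})d_{i-1}+C/R.
\]
Since $(1+2^{1-\gamma})^n\le R^{1/2}$ and $n$ is even, we conclude that
\[
R^{-\gamma}\psi=\bar y+O(R^{-1/2})\qquad\mbox{on }[\tfrac34\ell,\ell]\times[\tfrac78R,R].
\]
Applied to the block $j=1$, this shows that the mean $y$ read by the block $j=0$ is $\xi_1(\psi)+O(R^{-1/2})$. Applied to the block $j=0$, it gives $\xi_0(\psi)=\Psi(y)+c_0+O(R^{-1/2})$. The result follows.
\end{proof}

\section{Construction of the initial data}\label{s5}

From now on $R$ is fixed, and constants may depend on it.

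\begin{proposition}\label{source}
Let $m\in\mathbb N$ and $\delta_0>0$. There are a small $\eta>0$ and a continuous map $\bc\mapsto(w_0,w_1)$, from $\mathcal C$ to radial data in $C_c^\infty(\R^N)$ supported in $\{|x|\le2\}$ and with $\|w_0\|_{C^m}+\|w_1\|_{C^m}\le\delta_0$, such that the following holds.

For each $\bc$ there is a radial $C^2$ function $\bar w$ on $\{t\ge0,\ v\le\eta\}$ which has these initial data and is bounded in $C^1$ uniformly in $\bc$. It solves the equation in \eqref{wave} for $v\le0$ and for $u\ge-2+\eta$. The residual
\[
F:=-\big(\bar\psi_{uv}+q\bar\psi+\kappa g(\bar\psi)\big),\qquad \bar\psi:=|x|^\nu\bar w,
\]
satisfies, as $v\to0^+$ and uniformly in $\bc$,
\begin{equation}\label{emission}
\int|F(u,v)|\,du\le Cv^{\gamma-1},\qquad \int F(u,v)\,du=G_\bc'(v)+o(v^{\gamma-1}).
\end{equation}
\end{proposition}

The function $\bar w$ will be a small perturbation of a linear wave. For a solution of $\phi_{uv}+q\phi=0$, set $\Phi_i:=((v-u)^2\partial_v)^i\phi$. By induction one obtains the hierarchy of Newman--Penrose type \cite{NP}
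\begin{equation}\label{NP}
\partial_u\big((v-u)^{-2i}\Phi_i\big)=-\lambda_i(v-u)^{-2i}\Phi_{i-1},\qquad \lambda_i:=\nu(\nu-1)-i(i-1).
\end{equation}
Fix an even integer $k$ with $\gamma/p<k<\nu$, so that $\lambda_1,\dots,\lambda_k>0$. The next lemma is proved in the appendix.

\begin{lemma}\label{linear}
For every small $\eta>0$ there are a smooth solution $\phi$ of $\phi_{uv}+q\phi=0$ on $[-2-\eta,-2+4\eta]\times[-\eta,\eta]$, numbers $\theta,d>0$ and $u_-<u_+$, and finitely many disjoint closed intervals $J_\pm=[u_\pm-2d,u_\pm+2d]$, $L_1,L_2,\dots$ in $(-2,-2+\eta)$, with the following properties.
\begin{itemize}
\item[(i)] $\phi=\theta|x|^\nu$ for $u\ge-2+\eta$.
\item[(ii)] $\phi\ne0$ unless $|u-u_\pm|<d$ or $u$ is interior to some $L_i$. Moreover $\pm\phi>0$ for $d\le|u-u_\pm|\le2d$.
\item[(iii)] For $u\in L_i$ we have $\phi_u\phi_v>0$. The restriction of $\phi$ to $\{t=0\}$ has exactly one zero over $L_i$, where it changes sign and vanishes to infinite order.
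\item[(iv)] $\phi(u,0)=\pm e^{-\eta/|u-u_\pm|}$ on $J_\pm$, and $\Phi_i(u_\pm,0)=0$ for $i<k$. The function $\pm\Phi_k(u_\pm,\cdot)$ is positive, and its maximum is less than twice its minimum.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{source}]
We construct $\bar\psi=\mu\bar\phi$, with $\mu>0$ small. Piecewise, $\bar\phi$ solves one of the two polynomial equations
\begin{equation}\label{poly}
\bar\phi_{uv}+q\bar\phi\pm\mu^{p-1}\kappa\bar\phi^p=0.
\end{equation}
Each piece will converge to $\phi$ in $C^\infty$ as $\mu\to0$, uniformly in $\bc$. Over $J_\pm$ we use the sign $\pm$, and elsewhere the sign of $\bar\phi$. Thus $F$ can be nonzero only over $J_\pm$.

\step{Step 1. The values on the cone.} Choose $M$ so large that
\[
\rho_-(y):=My^{\gamma-p-2},\qquad \rho_+(y):=\rho_-(y)+G_\bc^{(p+2)}(y)/p!
\]
are both comparable to $y^{\gamma-p-2}$ on $(0,1]$. By Taylor's formula,
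\begin{equation}\label{taylor}
P_+(v)-P_-(v)=G_\bc'(v),\qquad\mbox{where }P_\pm(v):=\int_0^v(v-y)^p\rho_\pm(y)\,dy.
\end{equation}
For small $s>0$, let $\omega(s):=e^{-1/s}$ and define $y_\pm(s)$ by
\begin{equation}\label{quantile}
\int_0^{y_\pm(s)}\rho_\pm=2\kappa(u_\pm,0)\int_0^s\omega^p.
\end{equation}
Let $\varsigma(s):=\sum_{i\ge1}i\,\zeta_1(i(s^{-2}-i))$, where $0\le\zeta_1\in C_c^\infty(0,1)$ has integral $1$. In the variable $s^{-2}$, the function $\varsigma$ has integral $1$ on $[i,i+1]$ and is supported in a fraction $1/i$ of that interval. In the same variable, the densities of $\omega'ds$ and $\omega^pds$ have logarithmic derivatives tending to zero. Hence, as $s\to0$,
\begin{equation}\label{spikes}
\int_0^s\omega'\varsigma=(1+o(1))\,\omega(s),\qquad \int_{(0,s)\cap\{\varsigma\ne0\}}\omega^p=o\Big(\int_0^s\omega^p\Big).
\end{equation}
Set
\[
\beta_\pm(s):=\omega(s)y_\pm(s)+\frac{\omega'(s)\varsigma(s)}{q(u_\pm,0)}\quad\mbox{for }0<s\le s_0,
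\]
and $\beta_\pm(s):=\mu e^{-\eta/|s|}$ for $s<0$ and for $s\ge2s_0$. On $[s_0,2s_0]$ we interpolate with a cutoff function.

Since $|\rho_\pm^{(i)}(y)|\le C_iy^{\gamma-p-2-i}$, the functions $y_\pm$ and $\beta_\pm$ vanish to infinite order at $s=0$, uniformly in $\bc$. We may therefore choose $s_0=s_0(\mu)$ so that $\beta_\pm/\mu\to e^{-\eta/|s|}$ in $C^\infty$ as $\mu\to0$. The functions $\beta_\pm$ are positive for $s\ne0$. Only $\beta_+$ depends on $\bc$. This dependence is continuous pointwise, and hence in $C^\infty$ by the uniform bounds.

\step{Step 2. Construction of $\bar w$.} We work in $\{t\ge0,\ |v|\le\eta\}$ and proceed in the direction of increasing $u$. Away from the intervals $J_\pm$ and $L_i$, we continue the solution by solving \eqref{poly} with the sign of $\phi$. By (ii), $\bar\phi$ has that sign as well. The initial data are those of $\phi$, except near $J_\pm$.

To cross $L_i$, first continue with the old sign. By (iii), the zero set over $L_i$ is a smooth spacelike curve, and it is tangent to $\{t=0\}$ to infinite order. Join its part in $\{t\ge0\}$ to the part of $\{t=0\}$ with larger $u$. This gives a smooth spacelike curve carrying smooth Cauchy data. To the future of this curve, solve \eqref{poly} with the opposite sign. The two pieces form a $C^2$ function. Since $\bar\phi_u\ne0$, the sign in \eqref{poly} is that of $\bar\phi$ on both sides.

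To cross $J_\pm$, first continue with the sign $\pm$, forward and backward from $\{t=0\}$, to the whole rectangle $J_\pm\times[-\eta,\eta]$. Then replace this solution by the solution of a Goursat problem on the rectangle. We keep the values on the left edge. On $v=0$ we prescribe a function which agrees with the old one near $u_\pm-2d$, equals $\pm\beta_\pm(u-u_\pm)/\mu$ for $u\ge u_\pm-d$, and converges to $\phi(\cdot,0)$. We also require
\begin{equation}\label{jets}
\partial_v^i\bar\phi(u_\pm,0)=0\qquad\mbox{for }i<k.
\end{equation}

To achieve \eqref{jets}, add to the prescribed function a small combination of $k-1$ functions in $C_c^\infty(u_\pm-2d,u_\pm-d)$. The derivatives in \eqref{jets} are obtained by integrating a triangular system of ordinary differential equations along $v=0$. For $\mu=0$ this system is \eqref{NP}. It shows that the variation of $\Phi_i(u_\pm,0)$ is the integral of the added function against an analytic kernel vanishing at $u_\pm$ to order exactly $i-1$. These kernels are linearly independent. By (iv) and the implicit function theorem, \eqref{jets} holds with coefficients that tend to $0$ and do not depend on $\bc$.

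The new solution defines new initial data over $J_\pm$. By a linear extension operator, continuous in $C^\infty$, we join them to those of $\phi$ just to the right of $J_\pm$.

For $|x|\le1-\eta$ we take the data $(\mu\theta,0)$, in accordance with (i). Thus $\bar w$ is independent of $x$ for $v\le-\eta$. At time $t=\eta$, the Cauchy data of $\bar w/\mu$ on $\{|x|\le1\}$ converge to $(\theta,0)$ in $C^\infty$. The standard small data theory for $w''-\Delta w+w^p=0$ on a bounded time interval then extends $\bar w$ to $\{t\ge\eta,\ v\le\eta\}$, with $\bar w/\mu\to\theta$ in $C^1$. In particular $\bar w>0$ there.

Finally we extend the initial data beyond $|x|=1+\eta$ and cut them off. They are smooth, continuous in $\bc$, and $O(\mu)$ in $C^m$. We now fix $\mu$ small.

\step{Step 3. There is no residual for $v\le0$.} We show that $\bar\psi\ge0$ for $u\in J_+$ and $v\le0$. The same argument applies to $-\bar\psi$ over $J_-$. By (ii) we may assume $u\ge u_+-d$.

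By \eqref{jets}, (iv) and Taylor's formula in the variable $-1/(v-u_+)$, and since $k$ is even,
\[
0\le\bar\psi(u_+,v')\le2\bar\psi(u_+,v)\qquad\mbox{for }v\le v'\le0.
\]
With $W:=q+\kappa\bar\psi^{p-1}$, which is positive and bounded, we have
\[
\bar\psi(u,v)=\beta_+(u-u_+)+\bar\psi(u_+,v)+\int_{u_+}^u\int_v^0W\bar\psi.
\]
For $u\ge u_+$, Picard iteration gives $\bar\psi\ge0$. For $u\le u_+$, the function $\beta_+(u-u_+)$ is decreasing. So on $[u,u_+]\times[v,0]$ the sum of the first two terms is at most twice its value at $(u,v)$. The double integral is then $O(\eta^2)$ times this value, and again $\bar\psi\ge0$.

\step{Step 4. The residual for $v>0$.} Over $J_\pm$ we have $F=\pm2\kappa\,(\mp\bar\psi)_+^p$, where $(\cdot)_+$ is the positive part. By \eqref{taylor}, it suffices to prove that
\begin{equation}\label{goal}
2\int_{J_\pm}\kappa\,(\mp\bar\psi)_+^p\,du=P_\pm(v)+o(v^{\gamma-1}).
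\end{equation}
We treat the sign $+$ and write $s=u-u_+$. Points with $|s|$ bounded below do not contribute for small $v$, since $\beta_+$ is bounded below there.

By \eqref{jets} and the equations along $v=0$, we have $|\partial_v^i\bar\psi(u,0)|\le C|\int_0^s\beta_+|$ for $1\le i<k$. For $s<0$, monotonicity of $\beta_+$ gives $\bar\psi\ge-Cv^k$. For $s>0$, by \eqref{spikes},
\[
\bar\psi_v(u,0)=-\int_0^s(q\beta_++\kappa\beta_+^p)=-(1+o(1))\,\omega(s).
\]
Therefore
\[
-\bar\psi(u,v)=(1+o(1))\,\omega(s)v-\beta_+(s)+O(v^k)\qquad\mbox{as }s,v\to0^+.
\]
Since $kp>\gamma$, the terms $O(v^k)$ are negligible in \eqref{goal}, by Minkowski's inequality.

For any $\epsilon>0$ and small $s,v$, the positive part of the remaining expression lies between $\omega\,((1-\epsilon)v-y_+)_+\mathbf 1_{\{\varsigma=0\}}$ and $\omega\,((1+\epsilon)v-y_+)_+$. By \eqref{quantile},
\[
2\kappa(u_+,0)\int\omega^p\,(v-y_+)_+^p\,ds=P_+(v).
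\]
By \eqref{spikes}, the set $\{\varsigma\ne0\}$ contributes $o(v^{\gamma-1})$ to this integral. Since $P_+((1\pm\epsilon)v)=P_+(v)+O(\epsilon v^{\gamma-1})$, we obtain \eqref{goal}, uniformly in $\bc$.
\end{proof}

\section{Proof of the main result}\label{s6}

\begin{proof}[Proof of Theorem \ref{main}]
Consider the data of Proposition \ref{source}. Let $w$ be any radial energy solution with the data corresponding to $\bc\in\mathcal C$, and let $\psi=|x|^\nu w$. All the estimates below are uniform in $\bc$ and $w$.

\step{Step 1. The solution before time $1$.} Let $\tilde w=\bar w$ for $v\le0$. For $v\ge0$ and $t<1$, define $\tilde w$ by solving \eqref{null} with the given initial data and with the values of $\bar\psi$ on $v=0$. For $t\le T<1$ this region stays away from the axis, so the energy controls the supremum norm. Thus $\tilde w$ exists for $t<1$ and is $C^2$. By Lemma \ref{weakstrong}, $w=\tilde w$ for $t<1$. In particular $\mathcal E(t)=\mathcal E(0)$ for $t<1$.

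The difference $\chi=\psi-\bar\psi$ vanishes for $v\le0$ and has zero Cauchy data. For small $v>0$ it solves
\[
\chi_{uv}+P\chi=F,\qquad 0\le P\le\frac C{(v-u)^2}+C\kappa|\chi|^{p-1}.
\]
Consider the region $u\le-Mv$. If $|\chi|\le Cv^\gamma$ there, then $P\le C(v-u)^{-2}$, and the double integral of $P\chi$ is $O(v^\gamma/M)$. For large $M$, Picard iteration and \eqref{emission} therefore give, when $-2+\eta\le u\le-Mv$ and $v\to0^+$,
\begin{equation}\label{far}
|\chi|\le Cv^\gamma,\qquad |\chi_u|\le\frac{Cv^{\gamma+1}}{u^2},\qquad |\chi_v-G_\bc'(v)|\le\frac{Cv^\gamma}{|u|}+o(v^{\gamma-1}).
\end{equation}

\step{Step 2. The energy flux.} Fix $M'\ge M$, and let $v_0>0$ be small. Consider the ball $\{v\le v_0\}$ at time $t_0=1-M'v_0$. The contribution of $\bar w$ to its energy is $O((M'v_0)^N)=o(v_0^{2\gamma-1})$. By \eqref{far}, the energy of $w$ in this ball is at most
\begin{equation}\label{ball}
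C(N,p)\int_0^{v_0}|G_\bc'|^2+\Big(\frac C{M'^2}+o(1)\Big)v_0^{2\gamma-1}\qquad\mbox{as }v_0\to0.
\end{equation}
At later times $t<1+v_0$, the energy in $\{v>v_0\}$ equals its value at $t_0$ plus the flux through $\{v=v_0\}$. The total energy is at most $\mathcal E(0)=\mathcal E(t_0)$. Hence this flux is bounded by \eqref{ball}. After changing $C(N,p)$ and $C$, we get the bound \eqref{ball} for
\begin{equation}\label{fluxw}
\int_{-2M'v_0}^{v_0}|x|^{2\nu}w_u(u,v_0)^2\,du.
\end{equation}

\step{Step 3. A recursion for all energy solutions.} We claim that there is $j_0$, independent of $\bc$ and $w$, such that
\begin{equation}\label{recursion}
|\xi_j(\psi)-\Psi(\xi_{j+1}(\psi))-c_j|\le\tfrac1{10}\qquad\mbox{for all }j\ge j_0.
\end{equation}
Otherwise, take a sequence of counterexamples with $j\to+\infty$, and rescale them to $R^{j\gamma}\psi(R^{-j}u,R^{-j}v)$. Along a subsequence, the shifted parameters $(c_{j+i})_{i\ge0}$ converge to some $\bc^*\in\mathcal C$.

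Since $\nu>\gamma$, the rescaled functions $\bar\psi$ tend to zero in $C^1_{loc}$ on $\{u\le-Mv\}$. On compact subsets of $\{0<v\le1,\ u<v\}$, the estimates \eqref{far} and \eqref{fluxw} bound the rescaled solutions, and bound their $u$-derivatives in $L^2(du)$. Integrating \eqref{null} in $u$ then bounds their $v$-derivatives. So a subsequence converges locally uniformly to a solution $\psi^*=|x|^\nu w^*$ of \eqref{null}.

By \eqref{far}, $|\psi^*|\le Cv^\gamma$ for $u\le-Mv$, and $\psi^*_v\to G'_{\bc^*}$ as $u\to-\infty$. Hence $\psi^*$ satisfies \eqref{control}. Letting $j\to+\infty$ and then $M'\to+\infty$ in the bound for \eqref{fluxw}, we get
\[
\int_{-\infty}^v|x|^{2\nu}(w^*_u)^2\,du\le C(N,p)\int_0^v|G_{\bc^*}'|^2.
\]
By Hardy's inequality, \eqref{flux} holds with a constant $C_0$ depending only on $N$ and $p$. This is the constant with which $R$ is chosen. Proposition \ref{chain} now contradicts the failure of \eqref{recursion}.

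\step{Step 4. Oscillation of the minimizers.} Let $\xi_j^\eps(\bc):=\xi_j(|x|^\nu w_\eps)$, where $w_\eps$ is the minimizer with the data corresponding to $\bc$. By Lemma \ref{minimizers}(a), this is a continuous function of $\bc$. Fix $J\ge j_0$. By \eqref{recursion}, Lemma \ref{minimizers}(b) and the compactness of $\mathcal C$, for all sufficiently small $\eps$ we have
\begin{equation}\label{receps}
|\xi^\eps_j(\bc)-\Psi(\xi^\eps_{j+1}(\bc))-c_j|\le\tfrac15\qquad\mbox{for all }\bc\in\mathcal C,\quad j_0\le j\le J.
\end{equation}
In particular $|\xi_j^\eps|\le4$ for these $j$.

Let $c_J$ run through $[-2,2]$, keeping the other coordinates fixed. Along this segment $\xi_J^\eps$ passes from a value at most $-4/5$ to a value at least $4/5$. Suppose that $\xi^\eps_{j+1}$ oscillates by at least $1$ along the segment, where $j_0\le j<J$. By continuity it covers an interval of length $1$ in $[-4,4]$, so $\Psi(\xi^\eps_{j+1})$ takes both values $\pm1$. By \eqref{receps}, $\xi_j^\eps$ oscillates by at least $8/5$. By induction, \emph{$\xi^\eps_{j_0}$ oscillates by at least $1$ along every such segment, provided that $\eps$ is small in terms of $J$.}

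\step{Step 5. Conclusion.} For $i\ge2$, let $O_i$ be the set of $\bc\in\mathcal C$ such that $|\xi^\eps_{j_0}(\bc)-\xi^{\eps'}_{j_0}(\bc)|>1/4$ for some $\eps,\eps'<1/i$. This set is open. To see that it is dense, fix a nonempty open set and any $\eps'<1/i$. Shrink the open set so that $\xi_{j_0}^{\eps'}$ oscillates on it by less than $1/8$. For large $J$ it contains a full segment in the direction of $c_J$. By Step 4, some point of this segment belongs to $O_i$.

By Baire's theorem there is $\bc\in\bigcap_iO_i$. For this $\bc$,
\[
\limsup_{\eps\to0}\xi^\eps_{j_0}(\bc)-\liminf_{\eps\to0}\xi^\eps_{j_0}(\bc)\ge\tfrac14.
\]
Choose two vanishing sequences realizing the upper and the lower limit. By Lemma \ref{minimizers}(b), subsequences of the corresponding minimizers converge to energy solutions. The functional $\xi_{j_0}$ takes different values on them.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{linear}]
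We use the variable $z=(u+2)/\eta$, and set $z_-=1/3$, $z_+=2/3$ and $d_0=1/100$. The points $u_\pm$ correspond to $z_\pm$, and $d=d_0\eta$. For a function $B$ of $z$, write $B_0=B$ and $B_i(z)=\int_z^1B_{i-1}$.

\step{Step 1. A profile.} We construct a smooth function $B$ on $[-1,+\infty)$, independent of $\eta$, with the following properties.
\begin{itemize}
\item[(a)] $B=\pm e^{-1/|z-z_\pm|}$ for $|z-z_\pm|\le2d_0$, and $\pm B>0$ on $[z_\pm+2d_0,z_\pm+3d_0]$. Moreover $B<0$ on $[-1,z_-)$, $B=e^{-1/(1-z)}$ on $[1-3d_0,1)$, and $B=0$ for $z\ge1$.
\item[(b)] $B$ has finitely many other zeros. Near each of them $B$ is monotone, changes sign and vanishes to infinite order. At such a zero, $B_1$ is nonzero and has the sign of $B$ just to the right.
\item[(c)] $B_i(z_\pm)=0$ for $1\le i<k$, and $B_k(z_\pm)=\pm1$.
\end{itemize}

We choose $B_1$ and set $B=-B_1'$. Prescribe $B_1$ on $[-1,z_-+3d_0]$, on $[z_+-3d_0,z_++3d_0]$ and for $z\ge1-3d_0$, according to (a) and with $B_1(z_\pm)=0$. The remaining conditions in (c) are moment conditions on $B_1$. They can be met by a bounded function on the two gaps, treating the right gap first.

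Let $M$ exceed the supremum of the resulting function. On the gaps it is a weak$^*$ limit of smooth functions which continue the prescribed pieces and oscillate between $-M$ and $M$. We may take them with nonzero derivative except at their extrema. There they equal $\pm M$, and their derivative is locally monotone and vanishes to infinite order. All local maxima are then positive and all local minima negative, which gives (b). The arbitrarily small errors in (c) are removed by small perturbations supported in the intervals $(z_\pm+2d_0,z_\pm+3d_0)$.

Around each zero in (b), choose a small closed interval on which $B$ is monotone and $|B|\le|B_1|/4$. In the variable $u$, these are the intervals $L_i$.

\step{Step 2. An outgoing wave.} Let $u_1=-2+\eta$. Choose a smooth function $v_*(u)\in[-\eta,\eta]$, equal to $0$ on $J_\pm$ and to $-2-u$ on each $L_i$. Given a smooth function $D(z)$ vanishing for $z\ge1$, the equation
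\[
\phi(u,v)=D(z)+\int_{v_*(u)}^v\int_u^{u_1}q\phi
\]
has, by contraction, a unique solution $\phi[D]$ vanishing for $u\ge u_1$. It is smooth, solves $\phi_{uv}+q\phi=0$, and equals $D$ on the curve $v=v_*(u)$. Since $v-u=2+O(\eta)$, by \eqref{NP} we have, uniformly in $v$,
\begin{equation}\label{asym}
\phi[D]=D+O\Big(\eta^2\sup_{[z,1]}|D|\Big),\qquad \Phi_i=\lambda_1\cdots\lambda_i\,\eta^i\big(D_i(z)+O(\eta\sup|D|)\big),\quad 1\le i\le k.
\end{equation}

Choose $k-1$ test functions in each interval $(z_\pm+2d_0,z_\pm+3d_0)$, so that the map $D\mapsto(D_i(z_\pm))_{1\le i<k}$ is invertible on their span. This is possible because its matrix is block triangular. By \eqref{asym}, for small $\eta$ the map $D\mapsto(\eta^{-i}\Phi_i(u_\pm,0))_{1\le i<k}$ is uniformly invertible on this span too. By (c), adding to $B$ an element of the span of size $O(\eta)$ gives a solution $\phi^{\rm o}$ that satisfies (iv).

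By \eqref{asym}, $\phi^{\rm o}$ has the sign of $B$ wherever $|B|$ is bounded below. It is nonnegative for $z\ge1-3d_0$, because $B$ decreases there.

Over $L_i$ we have $\phi^{\rm o}=B$ on $\{t=0\}$, and
\[
\phi^{\rm o}_v=\frac{\lambda_1\eta}4\big(B_1+O(\eta)\big),\qquad \phi^{\rm o}_u=\frac{B'}\eta+\phi^{\rm o}_v(u,v_*(u))-\int_{v_*(u)}^vq\phi^{\rm o}.
\]
By (b), the first two terms in the last expression cannot have opposite signs. The integral is at most $\frac{\lambda_1\eta}4(2|B|+O(\eta))$ in absolute value. Since $|B|\le|B_1|/4$, property (iii) follows.

\step{Step 3. The positive background.} The function $|x|^\nu$ solves the linear equation. Let $D$ be its trace on $v=v_*(u)$, multiplied by a cutoff equal to $1$ for $z\le1-2d_0$ and to $0$ for $z\ge1-d_0$. Add to $D$ a combination of the above test functions, so that $\phi^{\rm b}:=|x|^\nu-\phi[D]$ has $\Phi_i(u_\pm,0)=0$ for $1\le i<k$.

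Then $\phi^{\rm b}=|x|^\nu$ for $z\ge1-d_0$, and $\phi^{\rm b}$ vanishes on the curve $v=v_*(u)$ over $J_\pm$ and over each $L_i$. For $\theta>0$ small in terms of $\eta$, the function $\phi:=\phi^{\rm o}+\theta\phi^{\rm b}$ satisfies (i)--(iv).
\end{proof}

\end{document}
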